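\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{a4}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}

\title{Singularities of affine special K\"ahler metrics\\ in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
At every point of a smooth base of a holomorphic Lagrangian fibration, the special K\"ahler metric is shown to be asymptotic to the product of a special K\"ahler cone and a logarithmically rescaled flat metric on $\C^k/W$, where $W$ is a Weyl group. The dimension and the singularities of the discriminant are arbitrary. The model is unique, and every such product is the model of an integral special K\"ahler metric.
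\end{abstract}

\section{Introduction}

The base of a holomorphic Lagrangian fibration carries a special K\"ahler metric away from the discriminant~\cite{Fr,Hi}. The singularities along the discriminant are an essential part of the geometry, since complete special K\"ahler metrics are flat~\cite{Lu}. In complex dimension one, Haydys~\cite{Ha} showed that a singularity at which the cubic form has finite order is either conical, $|z|^\beta|dz|^2$, or logarithmic, $-|z|^m\log|z|\,|dz|^2$. For refinements and applications see~\cite{CH,HX,SZ,SWX}.

Much less is known in higher dimensions. Tosatti and Zhang~\cite{TZ} and Li and Tosatti~\cite{LT} estimated the metric on a resolution of the discriminant. Local models have been found for the $SL_2(\C)$ Hitchin base, along the strata of nodal spectral curves by Huang, Wang and Xu~\cite{HWX}, and near a quadratic differential with a quadruple zero in genus two by Wang and Xu~\cite{WX}. In physics one expects every point of a Coulomb branch to be governed by a superconformal theory or by an infrared free gauge theory, see for example~\cite{AM}. We prove a geometric form of this expectation. The two types found by Haydys turn out to account for all singularities of bases of Lagrangian fibrations: to leading order, each singularity is the product of a conical and a logarithmic one.

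An (affine) special K\"ahler structure consists of a K\"ahler structure $(g,I,\om)$ and a flat torsion-free connection $\nabla$ with $\nabla\om=0$ and $d^\nabla I=0$. Let $D$ be an analytic hypersurface in a complex manifold $B$. We call a special K\"ahler structure on $B\setminus D$ \emph{admissible} if
\begin{itemize}
\item[(A1)] it is integral, i.e., the holonomy of $\nabla$ preserves a lattice;
\item[(A2)] near each point of $B$ the metric $g$ dominates a smooth metric;
\item[(A3)] near each point of $B$ the form $\om$ has a bounded potential.
\end{itemize}
These conditions hold for Lagrangian fibrations, see Proposition~\ref{P:fib}.

A \emph{special K\"ahler cone} with weights $\Delta_i>0$ is an admissible structure on the complement of a weighted homogeneous hypersurface in $\C^l$ whose special coordinates can be chosen homogeneous of degree one under $\xi'=\sum\Delta_iu_i\,\partial/\partial u_i$. The function $K'=|\xi'|^2$ is then a potential, and is the squared radius of the cone.

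A \emph{Weyl group} is a finite group $W\subset O(k)$ which is generated by reflections and preserves a lattice; it may have fixed vectors or be trivial. Basic invariants $v_1,\dots,v_k$ of degrees $d_1,\dots,d_k$ identify $\C^k/W$ with $\C^k$. We write $g''$ for the flat metric of $\C^k/W$ and $K''(v)$ for the squared distance to the origin.

From now on $B\subset\C^n$ is a ball centred at the origin. For $p\in B\setminus D$ let $\dist(p)$ be the infimum of the lengths of paths in $B\setminus D$ which start at $p$ and tend to the origin. For small $r>0$ we always write $L=\log(1/r)$.

\begin{thm}\label{T:main}
Let $(g,\nabla)$ be an admissible special K\"ahler structure on $B\setminus D$. Then there are an integer $0\le k\le n$, holomorphic coordinates $(u,v)\in\C^{n-k}\times\C^k$ centred at the origin, a special K\"ahler cone $g'$ on $\C^{n-k}$ with rational weights $\Delta_i\ge1$, and a Weyl group $W\subset O(k)$ with basic invariants $v_j$, such that the following holds.
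\begin{itemize}
\item[(i)] Put $\delta_r(u,v)=\bigl(r^{\Delta_i}u_i,\ (r/\sqrt L)^{d_j}v_j\bigr)$. Then
\[
r^{-2}\delta_r^*g\longrightarrow g'\oplus g''\qquad\text{as } r\to0,
\]
smoothly on compact subsets of the complement of an algebraic hypersurface in $\C^n$. The connections $\delta_r^*\nabla$ converge there to the product of the connection of the cone and the Levi-Civita connection of $g''$.
\item[(ii)] Uniformly as $(u,v)\to0$ in $B\setminus D$,
\[
\dist(u,v)^2=(1+o(1))\Bigl(K'(u)-\tfrac12K''(v)\log\bigl(K'(u)+K''(v)\bigr)\Bigr).
\]
\end{itemize}
The pair $(g',W)$ is unique up to isomorphism, and every such pair occurs.
\end{thm}

In particular, all logarithmic directions degenerate at the same rate, and iterated logarithms do not appear in the leading term. For $n=1$ the case $k=0$ is the conical one, while $k=1$ gives $-\log|z|\,|dz|^2$ for $W=\{1\}$ and $-|z|^{-1}\log|z|\,|dz|^2$ for $W=\{\pm1\}$. Note that~\cite{Ha} also covers metrics which are not admissible, and that we do not classify the cones.

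\begin{cor}\label{C:main}
Theorem~\ref{T:main} applies at every point of the base of a Lagrangian fibration of a holomorphic symplectic K\"ahler manifold over a complex manifold. The volume density at such a point exists and is rational:
\[
\lim_{r\to0}\frac{\vol\{\dist\le r\}}{\pi^nr^{2n}/n!}=\frac1{|W|\,\Delta_1\cdots\Delta_{n-k}}.
\]
\end{cor}

This includes the Hitchin fibrations of smooth moduli spaces of Higgs bundles of any rank. It also includes all Lagrangian fibrations of projective hyperK\"ahler manifolds, whose bases are smooth according to~\cite{OAI}.

The proof starts from a volume estimate, which shows that the rescaled metrics do not collapse everywhere. Where they do not collapse, the symmetry of the cubic form leaves only the two scales $r$ and $r/\sqrt L$. We then lift an Euler vector field of the limit to $B$ by $L^2$ estimates and obtain $(u,v)$ from its eigenfunctions. The idea of producing such a field by $L^2$ estimates comes from G.~Liu's work on nonnegative bisectional curvature~\cite{Li}. The use of the graded ring of a metric filtration follows Donaldson and Sun~\cite{DS}.

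\section{Special coordinates near a normal crossing divisor}

We shrink $B$ whenever convenient and enlarge $D$ so that $0\in D$. The symbols $\lesssim$ and $\asymp$ denote inequalities up to positive constants, and $dd^c=\frac i2\partial\bar\partial$.

By~\cite{Fr}, flat Darboux coordinates are the real parts of holomorphic special coordinates $a,b\in\C^n$. The functions $a_i$ are local coordinates, and
\[
db=\tau\,da,\qquad H=\im\tau>0,\qquad g=\sum H_{ij}\,da_i\,d\bar a_j .
\]
The matrix $\tau$ is symmetric, and so is the cubic form $C_{ijl}=\partial\tau_{ij}/\partial a_l$. Since $H$ is pluriharmonic, the curvature is
\begin{equation}\label{E:curv}
R_{i\bar jk\bar l}=\tfrac14\sum H^{pq}\,C_{ikp}\,\overline{C_{jlq}}.
\end{equation}
Thus the tangent bundle is Nakano semipositive. In particular $\log|\alpha|_g$ is plurisubharmonic for each holomorphic form $\alpha$.

Let $V$ be the local system of $\nabla$-parallel vector fields. Then $(da,db)$ is a closed $V_\C$-valued holomorphic $1$-form. Suppose that $Z=(a,b)$ is a single-valued primitive, and put $c=b-\tau a$. The function $K=\im(\bar a\cdot b)$ and the holomorphic form $\kappa=b\cdot da-a\cdot db=c\cdot da$ do not depend on the Darboux frame. We have $\partial K=(H\bar a+\frac i2\bar c)\cdot da$, and therefore
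\begin{equation}\label{E:K}
dd^cK=\om,\qquad K=\bar aHa+\im(\bar a\cdot c),\qquad |\partial K|^2=K+\tfrac14|\kappa|^2 .
\end{equation}
Here norms of $(1,0)$-forms are taken with $H^{-1}$, so that $|\operatorname{grad}K|=2|\partial K|$.

By (A1) there is a finite Galois cover of $B\setminus D$ on which the holonomy is trivial modulo $3$. Extend it to a normal branched cover of $B$ and resolve the singularities. This gives a manifold $Y$ and a projective map $\pi\colon Y\to B$, unramified over $B\setminus D$, such that $E=\pi^{-1}(D)$ is a simple normal crossing divisor and $F=\pi^{-1}(0)$ is a union of its components. We omit $\pi^*$ from the notation. A \emph{chart} is a coordinate system $(x_1,\dots,x_m,t)$, $t\in\C^{n-m}$, centred at a point $o\in F$ and defined near the closed unit polydisc, in which the components of $E$ are $E_j=\{x_j=0\}$. Put $y_j=-\log|x_j|$.

\begin{lem}\label{L:tau}
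In each chart there is a Darboux frame in which $da$ is single-valued and
\[
\tau=-i\sum N_j\log x_j+\tau_0,\qquad H\asymp 1+\sum y_jN_j .
\]
Here the $N_j$ are real positive semidefinite matrices, and $\tau_0$ is holomorphic on the polydisc with $\im\tau_0>0$.
\end{lem}

\begin{proof}
The local system $V$ underlies a polarized real variation of Hodge structure of weight one and contains a lattice. By the monodromy theorem~\cite[(4.5), (6.1)]{Sch}, the monodromy $T$ over any punctured holomorphic disc satisfies $(T^e-1)^2=0$ for some $e\ge1$. Since $T\equiv1$ modulo $3$, we may take $e=1$. Applying this to the commuting local monodromies $T_i$, $T_j$ and to $T_iT_j$ gives $\log T_i\log T_j=0$. Hence the images of all $\log T_j$ lie in one Lagrangian subspace, which we take to be $\{\re da=0\}$. Then $da$ and $H$ are single-valued.

A positive pluriharmonic function on the complement of $E$ is a nonnegative combination of the $y_j$ plus a function which is pluriharmonic on the polydisc. Applied to the quadratic form $H$, this gives the formula for $\tau$. Finally, $\im\tau_0=H>0$ on the distinguished boundary, so $\im\tau_0>0$ everywhere.
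\end{proof}

The extension of special coordinates to a resolution, which is the first step of the next proof, was also used in~\cite{TZ,LT}.

\begin{lem}\label{L:pot}
Near the origin there is a single-valued primitive $Z$ such that, in the frames of Lemma~\ref{L:tau}, $a$ and $c$ are holomorphic and vanish on $F$. The function $K$ extends to a continuous plurisubharmonic function on $B$ with $K(0)=0$. In particular, the bounded potentials of an admissible structure are continuous.
\end{lem}

\begin{proof}
Let $\varphi$ be a bounded potential, extended plurisubharmonically to $B$. Its pull-back shows that $\om$ has locally finite mass on $Y$. Since $H\gtrsim1$, the forms $da_i$ are square integrable and extend holomorphically. Normalize $a(o)=0$.

The residue of $d\tau\wedge da=0$ along $E_j$ shows that $N_ja$ is constant on $E_j$, hence divisible by $x_j$. So $dc=-d\tau\,a$ is holomorphic, and we normalize $c(o)=0$. This defines a single-valued primitive in the chart. Its potential $K$ is continuous on the polydisc by~\eqref{E:K}.

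The difference $K-\varphi$ is pluriharmonic on the polydisc, $K-\e|a|^2$ is plurisubharmonic for small $\e>0$, and $\varphi$ is constant on $F$. Therefore $-|a|^2$ is plurisubharmonic on each component of $F$, and $a$ vanishes on $F$. The equation $dc=-d\tau\,a$ then shows that $c$ vanishes on $F$ too.

Consequently $(a,b)\to0$ along the radii of any holomorphic disc which is centred on $F$ and not contained in $E$. Two primitives differ by a parallel section, so this property determines the primitive. Hence the local primitives agree near $F$. A disc through $0\in B$ lifts, after a ramified change of parameter, to every sheet of $Y$. Thus $Z$ is invariant under deck transformations and descends to $B\setminus D$. Finally, $K-\varphi$ extends pluriharmonically to $B$, and $K$ is continuous because $K\circ\pi$ is continuous and $\pi$ is proper.
\end{proof}

\begin{lem}\label{L:mono}
After further blow-ups of $Y$, each point of $F$ is the centre of a chart in which
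\begin{equation}\label{E:mono}
|c|\lesssim|a|\asymp|x^\beta|,\qquad K\asymp\bar aHa\asymp\sum_i\bigl(1+\ell_i'(y)\bigr)e^{-2\ell_i(y)} .
\end{equation}
Here $\{x^\beta=0\}=F$, the sum is finite, and $\ell_i,\ell_i'$ are linear forms with nonnegative coefficients. In particular, $K>0$ on $B\setminus\{0\}$ and $|\kappa|^2\lesssim K$.
\end{lem}

\begin{proof}
The components of $Z$ in a frame of the canonical extension of $V\otimes\mathcal O$~\cite{De} are $(a,\,c+\tau_0a)$. Hence $a$ and $c$ generate a globally defined ideal sheaf $\mathfrak a$. Its formation commutes with blow-ups, because the local monodromies are unipotent. The image in $B$ of its zero set is an analytic set on which $K$ vanishes. By (A2) the function $K$ is strictly plurisubharmonic, so this set is discrete. Thus we may assume that $\mathfrak a=(x^\beta)$ in each chart, with zero set $F$.

Write $(a,c)=x^\beta\bigl((a_0,c_0)+o(1)\bigr)$ near $o$, where $(a_0,c_0)\ne0$, and choose $j$ with $\beta_j>0$. Evaluating $dc=-d\tau\,a$ on $x_j\partial_{x_j}$ gives $\beta_jc_0=iN_ja_0$. Hence $a_0\ne0$ and $\im(\bar a_0\cdot c_0)\ge0$. So near $o$ we have $|c|\lesssim|a|\asymp|x^\beta|$ and
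\[
K\asymp\bar aHa\asymp|x^\beta|^2\Bigl(1+\sum_jy_j\bigl(|x_j|^2+|x^{-\beta}N_ja|^2\bigr)\Bigr),
\]
where we used that $y_j|x_j|^2$ is bounded.

The ideal $(x_j,\,x^{-\beta}N_ja)$ is again globally defined: it cuts out the locus in $E_j$ where the residue of the connection annihilates $x^{-\beta}Z$. Blow up so that these finitely many ideals become monomial. The old $y_j$ become linear forms in the new ones up to bounded terms, which gives the last expression in~\eqref{E:mono}. The other estimates persist, since $\mathfrak a$ remains principal.
\end{proof}

\begin{lem}\label{L:vol}
For small $r$ we have $\vol\{K\le r^2\}\gtrsim r^{2n}$. Moreover, $\dist\le\sqrt K$ near the origin.
\end{lem}

\begin{proof}
The coefficients of $\om$ and $dK$ grow at most logarithmically along $E$. Let $\chi_\e$ be standard cut-off functions on $Y$ which vanish near $E$ and equal $1$ outside its $\e$-neighbourhood. Then, over compact subsets of $Y$,
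\begin{equation}\label{E:cut}
\int|d\chi_\e\wedge d^cK\wedge\om^{n-1}|\to0 .
\end{equation}
So we may integrate by parts. Let $\psi$ be smooth and nonincreasing, with $\psi(0)=1$ and $\psi=0$ on $[1,\infty)$, and put $J(s)=\int\psi(K/s)\,\om^n$. By~\eqref{E:K},
\[
nJ(s)=-\frac1s\int\psi'(K/s)\,|\partial K|^2\om^n\ge-\frac1s\int\psi'(K/s)\,K\,\om^n=sJ'(s).
\]
Thus $s^{-n}J(s)$ is nonincreasing, which proves the first claim.

The field $-\operatorname{grad}K$ has constant divergence. Let $A$ be a compact set of points whose trajectories run into $E$ within a fixed time. For small $\e$ the function $\chi_\e$ drops from $1$ to $0$ along each of them, so $\vol A$ is bounded by a constant times the integral in~\eqref{E:cut}. Hence almost every trajectory exists for all positive time. Since $|\operatorname{grad}K|\ge2\sqrt K$, such a trajectory tends to the origin and has length at most the initial value of $\sqrt K$. The second claim follows by continuity.
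\end{proof}

\section{A non-degenerate scaling limit}

In a chart put $g_{\log}=\sum|dx_j/x_j|^2+|dt|^2$.

\begin{lem}\label{L:thick}
There are a sequence $r\to0$, a chart, and points $p_r$ converging to its centre, such that $K(p_r)\le r^2$ and $g\asymp r^2g_{\log}$ at $p_r$.
\end{lem}

\begin{proof}
Cover $F$ by the polydiscs of radius $e^{-2}$ in finitely many charts satisfying~\eqref{E:mono}. Let $p$ be a point of one of them with $K(p)\le r^2$. Let $\Lambda$ be the list of linear forms consisting of the $\ell_i$ and the coordinates $y_j$. To these we assign the numbers
\[
h_{\ell_i}=\ell_i(y)-\tfrac12\log\bigl(1+\ell_i'(y)\bigr)-L+C_0,\qquad h_{y_j}=y_j .
\]
By~\eqref{E:mono} all of them are at least $1$, for a suitable constant $C_0$.

Suppose that $s\in\C^m$ satisfies $|\ell(s)|\le h_\ell/2$ for all $\ell\in\Lambda$. On the disc $\lambda\mapsto(e^{\lambda s_j}x_j,t)$, $|\lambda|\le1$, each $y_j$ changes by at most a factor $2$, and $\ell_i(y)$ decreases by at most $h_{\ell_i}/2$. Hence $H\asymp H(p)$ and $\bar aH(p)a\lesssim r^2$ on this disc. The same is true on discs of radius $1/2$ in the $t$-directions. Cauchy's estimate gives
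\[
r^{-2}g\lesssim\sum_{\ell\in\Lambda}h_\ell^{-2}\,|\ell(d\log x)|^2+|dt|^2\lesssim g_{\log}\qquad\text{at } p.
\]
Let $\theta$ be the determinant of the Hermitian form $r^{-2}g$ relative to $g_{\log}$. By the Cauchy--Binet formula, $\theta\lesssim\sum_{\Lambda_0}\prod_{\ell\in\Lambda_0}h_\ell^{-2}$, where $\Lambda_0\subset\Lambda$ runs over the bases of $(\R^m)^*$.

Fix such a basis. If the vectors $(h_\ell)_{\ell\in\Lambda_0}$ associated with $y$ and $\tilde y$ lie in the same unit cube, then $|y-\tilde y|\lesssim1+\log(1+|y-\tilde y|)$, so $|y-\tilde y|\lesssim1$. We sum over the unit cubes, using $\sum_{h\ge1}h^{-3/2}<\infty$, and over the charts. This gives the first of the inequalities
\[
\int_{K\le r^2}\theta^{3/4}\,d\vol_{\log}\lesssim1,\qquad\int_{K\le r^2}\theta\,d\vol_{\log}\gtrsim1 .
\]
The second is Lemma~\ref{L:vol}. Hence $\theta\gtrsim1$ at some point $p_r$, and then $r^{-2}g\asymp g_{\log}$ at $p_r$. Pass to a subsequence converging to a point of $F$ and take a chart centred there.
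\end{proof}

In this chart write $N(y)=\sum y_jN_j$. The Jacobian of $a$ does not vanish outside $E$, so
\begin{equation}\label{E:jac}
da_1\wedge\dots\wedge da_n=(\text{unit})\,x^\gamma\,\frac{dx_1}{x_1}\wedge\dots\wedge\frac{dx_m}{x_m}\wedge dt .
\end{equation}
Given $w,w'\in\Q^m$, we assign to $x^\alpha$ the \emph{degree} $(\alpha\cdot w,\alpha\cdot w')$ and to functions of $t$ the degree $(0,0)$. Degrees are ordered lexicographically. If all $x_j$ have positive degree, then a nonzero series $f=\sum x^\alpha f_\alpha(t)$ with exponents bounded below has a least degree $\nu(f)$. The finitely many terms of that degree make up the \emph{initial form} $\hat f$.

\begin{prop}\label{P:scales}
There are $w,w'\in\Q^m$, for which all $x_j$ have positive degree, and a real linear change of special coordinates $a=(a',a'')\in\C^{n-k}\times\C^k$, such that
\begin{equation}\label{E:scales}
\begin{gathered}
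N_j=\diag(0,*),\qquad N(w)=\diag(0,1_k),\\
\nu(a')\ge(1,0),\qquad\nu(a'')\ge(1,1),\qquad\nu(x^\gamma)=(n,k).
\end{gathered}
\end{equation}
\end{prop}

\begin{proof}
We pass to subsequences freely. Let $y=y(p_r)$, so that all $y_j\to\infty$, and assume $y_1\ge\dots\ge y_m$. In a real basis adapted to the flag of kernels of $N_1+\dots+N_j$ we have
\[
H\asymp\diag(Q_1,\dots,Q_n),\qquad Q_i\in\{1,y_1,\dots,y_m\}.
\]
Here $Q_i=1$ precisely when the $i$th basis vector is killed by all $N_j$. Put $\e_i=r/\sqrt{Q_i}$.

By~\eqref{E:mono}, $|a_i|\lesssim\e_i$ on $\{|x_j|=e^{-y_j}\}$, uniformly in $t$. Hence every exponent $\alpha$ occurring in $a_i$ satisfies
\begin{equation}\label{E:ineq}
\alpha\cdot y\ge L+\tfrac12\log Q_i-O(1).
\end{equation}
Only finitely many of these exponents are minimal for the componentwise order, and $a_i$ lies in the ideal generated by the corresponding monomials. Substitute $x_j\mapsto x_j(p_r)x_j$. Then $a_i/\e_i$ converges to a finite sum $\tilde a_i=\sum_{\alpha\in A_i}x^\alpha\tilde a_{i\alpha}(t)$, where
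\begin{equation}\label{E:eq}
\alpha\cdot y=L+\tfrac12\log Q_i+O(1)\qquad\text{for }\alpha\in A_i .
\end{equation}
By Lemma~\ref{L:thick} the forms $d\tilde a_i$ are independent at the point $x=(1,\dots,1)$, $t=0$. In particular, the exponents in $\bigcup A_i$ span $\R^m$.

It follows from~\eqref{E:eq} that $|y|\lesssim L$. Moreover $y/L$ converges to the unique solution $w$ of the equations $\alpha\cdot w=1$, $\alpha\in\bigcup A_i$, which is rational. Let $I''$ be the set of indices with $Q_i\asymp L$, and let $I'$ be its complement, on which $Q_i=o(L)$. The matrix $N(w)=\lim H/L$ is positive definite on the block $I''$ and vanishes elsewhere.

We claim that $Q_i=1$ for $i\in I'$. After the substitution, $d\tau$ converges to
\[
\Gamma=-i\sum N_j\,dx_j/x_j+d\tau_0(0,t).
\]
Therefore the numbers $\e_lC_{ijl}(p_r)$ converge to the coefficients of $\Gamma_{ij}$ in the coframe $d\tilde a_l$. For $i\in I'$ and $l\in I''$ the symmetry of the cubic form gives
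\[
\e_lC_{iil}=\sqrt{Q_i/Q_l}\;\e_iC_{ili}\to0 .
\]
Thus, at our point, $\Gamma_{ii}$ is a combination of the $d\tilde a_l$ with $l\in I'$.

Put $y'=y-Lw$ and $Q=\max_{i\in I'}Q_i$. Evaluate this relation on the vector $\sum y_j'x_j\partial_{x_j}$. By~\eqref{E:eq} we have $\alpha\cdot y'=O(1+\log Q)$ for $\alpha\in A_l$, $l\in I'$. Hence
\[
Q_i\asymp1+N(y)_{ii}=1+N(y')_{ii}\lesssim1+\log Q\qquad(i\in I').
\]
So $Q$ is bounded, and the claim follows.

Now~\eqref{E:eq} says that $\alpha\cdot y'$ is $O(1)$ for $i\in I'$ and $\frac12\log L+O(1)$ for $i\in I''$. Since the exponents span,
\[
y=Lw+\tfrac12(\log L)\,w'+O(1)
\]
for some rational $w'$. The $x_j$ have positive degree because $y_j\to\infty$. The bounds on $\nu(a')$ and $\nu(a'')$ follow from~\eqref{E:ineq}. Put $k=|I''|$. At $p_r$ we have $L^k|x^\gamma|^2\asymp r^{2n}$, which gives $\nu(x^\gamma)=(n,k)$. A linear change of $a''$ normalizes $N(w)$.
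\end{proof}

Let $S$ be the connected component of $E_1\cap\dots\cap E_m$ through the centre of the chart. It lies in $F$, so it is a projective manifold. The conclusion~\eqref{E:scales} holds in a chart centred at any point of $S$, where the coordinates of any further components of $E$ are counted among the $t$'s.

Indeed, $\log T_1,\dots,\log T_m$ and $\mathbf N=\sum w_j\log T_j$ are parallel endomorphisms of $V$ near $S$. The first line of~\eqref{E:scales} says that $\mathbf N$ has rank $k$ and that $\ker\mathbf N\subset\ker\log T_j$. The inequalities say that $\nu(Z)\ge(1,0)$ and $\nu(\mathbf NZ)\ge(1,1)$ in the canonical extension; they propagate along $S$ by the identity theorem. Finally, $\gamma_j$ is determined by the growth of $\om^n$ along $E_j$.

Since $\pi$ is projective, we may choose the functions $x_j$ and $t$ to be meromorphic near $F$. They give charts at all points of an affine Zariski open set $S^\circ\subset S$ which meets no other component of $E$. They also identify a neighbourhood of any compact subset of $S^\circ$ in $Y$ with a neighbourhood in $\C^m\times S^\circ$. Put
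\[
U=(\C^*)^m\times S^\circ,\qquad\Sigma_r(x,t)=\pi\bigl(r^{w_j}L^{-w_j'/2}x_j,\ t\bigr).
\]
On any relatively compact subset of $U$, and for all small $r$, the map $\Sigma_r$ is a local biholomorphism into $B\setminus D$ of multiplicity at most $\deg\pi$. If $\nu(f)=(\lambda,\mu)$, then
\begin{equation}\label{E:init}
r^{-\lambda}L^{\mu/2}f\circ\Sigma_r\to\hat f
\end{equation}
locally uniformly. Define vector fields on $U$ by
\[
\xi=\sum w_jx_j\partial_{x_j},\qquad\xi''=\sum w_j'x_j\partial_{x_j},\qquad\xi'=\xi-\xi'' .
\]

\begin{cor}\label{C:limit}
The special K\"ahler structures $r^{-2}\Sigma_r^*g$ converge on $U$ to a special K\"ahler structure $\hat g$. Locally it is the product of a conical one with Euler field $\xi'$ and a flat one with Euler field $\xi''$. Moreover,
\[
r^{-2}K\circ\Sigma_r\to\hat K=|\xi'|^2+|\xi''|^2,\qquad r^{-2}|\kappa|^2\circ\Sigma_r\to0,\qquad|\partial\hat K|^2=\hat K,
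\]
and $\hat K$ has polynomial growth on the affine variety $U$.
\end{cor}

\begin{proof}
By~\eqref{E:jac} and~\eqref{E:scales}, the components of $a'$ and $a''$ have least degree exactly $(1,0)$ and $(1,1)$, and their initial forms are local coordinates on $U$.

We have $\nu(c)\ge(1,0)$, while $\xi c=iN(w)a-(\xi\tau_0)a$ has only terms of degree greater than $(1,0)$. Since $\xi$ acts as the identity in degree $(1,0)$, it follows that $c\circ\Sigma_r=o(r)$. Let $\hat\tau$ be the upper left block of $\tau_0(0,t)$. From $b=\tau a+c$ we obtain
\begin{equation}\label{E:conv}
\Bigl(\frac{a'}r,\ \frac{b'}r,\ \frac{\sqrt L\,a''}r,\ \frac{b''}{r\sqrt L}\Bigr)\circ\Sigma_r\longrightarrow\bigl(\hat a',\ \hat\tau\hat a',\ \hat a'',\ i\hat a''\bigr).
\end{equation}
The left hand side consists of special coordinates for $r^{-2}\Sigma_r^*g$, and their period matrices converge to $\diag(\hat\tau,i1_k)$. In particular $d(\hat\tau\hat a')=\hat\tau\,d\hat a'$, so $\hat\tau$ depends on $\hat a'$ only. Also $\xi'=\hat a'\cdot\partial/\partial\hat a'$ and $\xi''=\hat a''\cdot\partial/\partial\hat a''$. Together with~\eqref{E:K} this proves all claims but the last.

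For the last one, regard $U$ as an open subset of the normal bundle of $S$. In a chart at any point of $S$, the functions $\hat a_i$ are polynomials in the normal coordinates with holomorphic coefficients, and $\im\hat\tau$ grows at most logarithmically along the other components of $E$. Since $S$ is compact, the claim follows.
\end{proof}

\section{Euler vector fields and weighted coordinates}

So far the limit lives on $U$. We now transfer it to the base. Let $(\mathcal O,\mathfrak m)$ be the local ring of $B$ at the origin, and let $R$ be its graded ring with respect to $\nu$. The coefficients of an initial form are sections of line bundles on $S$, so $R$ is a ring of regular functions on $U$.

The ring $R$ has transcendence degree $n$. Indeed, each of the meromorphic functions $x_j$, $t_l$ satisfies a polynomial equation over $\mathcal O$. The terms of least degree in this equation show that its initial form is algebraic over $R$.

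Choose $f_1,\dots,f_n\in\mathcal O$ with algebraically independent initial forms. Let $U_0\subset U$ be the affine open set on which $d\hat f_1\wedge\dots\wedge d\hat f_n\ne0$.

\begin{lem}\label{L:cutoff}
For every compact $A\subset U_0$ and every $\e>0$ there is a function $\chi\in C_c^\infty(U_0;[0,1])$ with $\chi=1$ on $A$ and
\[
\int|\bar\partial\chi|^2\,\hat Ke^{-\hat K}\,\hat\om^n<\e .
\]
\end{lem}

\begin{proof}
Embed $U_0$ as a closed subvariety of an affine space, and let $\varphi$ be the restriction of $\log(1+|\cdot|^2)$. Put $\psi=\log(1+\hat K)$ and $\Theta=(dd^c\psi)^{n-1}$. By Corollary~\ref{C:limit},
\[
dd^c\psi\ge(1+\hat K)^{-2}\hat\om,\qquad\psi\le C\varphi+C .
\]
For large $s$, the function $\max\{\psi+s,(C+1)\varphi\}$ equals $\psi+s$ on a given compact set and $(C+1)\varphi$ near infinity. So Stokes' theorem gives
\[
\int dd^c\varphi\wedge\Theta\le(C+1)^{n-1}\int(dd^c\varphi)^n<\infty .
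\]
Take $\chi=\chi_0(\varphi/s)$, where $\chi_0=1$ on $[0,\frac12]$ and $\chi_0=0$ on $[1,\infty)$. The integral in the statement is at most a constant times
\[
s^{-2}\int_{\varphi<s}d\varphi\wedge d^c\varphi\wedge\Theta\le s^{-1}\int dd^c\varphi\wedge\Theta ,
\]
which tends to zero as $s\to\infty$.
\end{proof}

Put $\zeta=\xi+\sqrt2\,\xi''$. It acts on functions of degree $(\lambda,\mu)$ as multiplication by $\lambda+\sqrt2\mu$, so distinct degrees give distinct eigenvalues. We extend degrees and initial forms to vector fields by giving $x_j\partial_{x_j}$ and $\partial_{t_l}$ the degree $(0,0)$.

\begin{prop}\label{P:lift}
There is a holomorphic vector field $\eta$ on $B$ with initial form $\zeta$.
\end{prop}

\begin{proof}
We first approximate $\zeta$. Let $\zeta^\sharp$ be the meromorphic vector field near $0\in B$ defined by $\zeta^\sharp f_i=(\lambda_i+\sqrt2\mu_i)f_i$, where $(\lambda_i,\mu_i)=\nu(f_i)$. By~\eqref{E:init}, $\Sigma_r^*\zeta^\sharp\to\zeta$ on $U_0$.

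Take $\chi$ from Lemma~\ref{L:cutoff}. Let $\chi_r(z)$ be the maximum of $\chi$ over $\Sigma_r^{-1}(z)$, or $0$ if this set is empty. Then $\chi_r$ is Lipschitz and compactly supported in $B\setminus D$, away from the poles of $\zeta^\sharp$. Let $\|\cdot\|_r$ be the $L^2$ norm on $B\setminus D$ for the metric $r^{-2}g$ and the weight $e^{-K/r^2}$. Since $|\zeta|^2\lesssim\hat K$, Corollary~\ref{C:limit} gives
\[
\limsup_{r\to0}\|\bar\partial(\chi_r\zeta^\sharp)\|_r^2\lesssim\e .
\]

Vector fields are $(n,0)$-forms with values in $TB\otimes\det TB$. By~\eqref{E:curv}, the curvature of this bundle with our weight is at least $i\partial\bar\partial K/r^2$ in the sense of Nakano. The manifold $B\setminus D$ is Stein, so the $L^2$ estimate for $(n,1)$-forms holds with respect to any K\"ahler metric on it, complete or not~\cite[VIII.6.1]{Dem}. We obtain a vector field $s$ with $\bar\partial s=\bar\partial(\chi_r\zeta^\sharp)$ and $\|s\|_r^2\lesssim\e$. The holomorphic field $\chi_r\zeta^\sharp-s$ is square integrable for the Euclidean metric by (A2), and therefore extends to $B$.

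Let $A$ exhaust $U_0$ and let $\e\to0$. This gives a sequence $r\to0$ and holomorphic vector fields $\eta_r$ on $B$ with
\begin{equation}\label{E:approx}
\Sigma_r^*\eta_r\to\zeta
\end{equation}
locally uniformly on $U_0$. By the maximum principle the same holds on $U$.

Next fix a chart at a point of $S^\circ$. A holomorphic vector field on $B$ has there a Laurent expansion in $x$, whose exponents are bounded below independently of the field. Let $P$ be the operator which discards the terms with $\alpha\cdot w>0$. For $\beta$ as in~\eqref{E:mono} we have $\beta\cdot w=1$. Hence some $x_j$ with $w_j>0$ defines a component of $F$ and divides all elements of $\mathfrak m$. So $P$ kills all fields vanishing to high order at the origin, and has finite rank.

Choose fields $\eta^1,\dots,\eta^N$ such that the $P\eta^l$ form a basis of the image of $P$ and have linearly independent initial forms $\hat\eta^l$. Since $P$ commutes with $\Sigma_r^*$, there are numbers $c_l(r)$ with
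\[
P\,\Sigma_r^*\eta_r=\sum_lc_l(r)\bigl(\hat\eta^l+o(1)\bigr),
\]
where the errors tend to zero in each Laurent coefficient. Consider the finitely many coefficients which occur in $\zeta$ or in some $\hat\eta^l$. By~\eqref{E:approx} and linear independence, the $c_l(r)$ converge to numbers $c_l$ with $\zeta=\sum c_l\hat\eta^l$. Only fields of degree $(0,0)$ can occur in this sum. Hence $\eta=\sum c_l\eta^l$ has initial form $\zeta$.
\end{proof}

\begin{cor}\label{C:coord}
There are holomorphic coordinates $z_1,\dots,z_n$ centred at the origin such that $R$ is the polynomial ring $\C[\hat z_1,\dots,\hat z_n]$.
\end{cor}

\begin{proof}
Let $\lambda(f)$ be the first component of $\nu(f)$. It takes values in a discrete set and is positive on $\mathfrak m$. So the ideal $\mathcal I=\{f:\lambda(f)>M\}$ has finite codimension. Partial derivatives on $B$ lower $\lambda$ by a bounded amount, and if $f\notin\mathfrak m^2$, then $f$ or one of its first derivatives is a unit. Hence $\mathcal I\subset\mathfrak m^2$ for large $M$.

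The derivation $\eta$ preserves the filtration of $\mathcal O/\mathcal I$ and acts on the graded pieces by distinct scalars. Its eigenspaces therefore split the filtration and give an isomorphism of algebras
\[
\mathcal O/\mathcal I\cong R/R_{\lambda>M}.
\]
The left hand side has embedding dimension $n$ for all large $M$. Hence $R$ is generated by $n$ homogeneous elements. They are algebraically independent, as $R$ has transcendence degree $n$. Any lifts of them generate $\mathcal O/\mathfrak m^2$ and thus are coordinates.
\end{proof}

\section{The local model}

Write $\nu(z_i)=(\lambda_i,\mu_i)$, so that $\lambda_i>0$, and put
\[
\delta_r(z)=\bigl(r^{\lambda_i}L^{-\mu_i/2}z_i\bigr),\qquad g_r=r^{-2}\delta_r^*g,\qquad K_r=r^{-2}K\circ\delta_r .
\]
By~\eqref{E:init}, $\delta_r^{-1}\circ\Sigma_r$ converges to the dominant morphism $\hat z\colon U\to\C^n$. The fields $\xi'$ and $\xi''$ descend to diagonal linear fields on $\C^n$, for which we keep the same names.

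The image of the set where $\hat z$ is a local biholomorphism is Zariski open and invariant under both fields. It contains the complement $\Om$ of an invariant hypersurface. By Corollary~\ref{C:limit}, the special K\"ahler structures $g_r$ converge smoothly on $\Om$ to a structure $g_\infty$, which is locally a product, and $K_r\to K_\infty=|\xi'|^2+|\xi''|^2$.

Every point of $\C^n$ lies on a disc with boundary in $\Om$. So the maximum of a plurisubharmonic function over a compact subset of $\C^n$ is bounded by its maximum over a suitable compact subset of $\Om$. We apply this to $K_r$, to $|dz_i|^2_{g_r}$ and to $r^{-2}|\kappa|^2\circ\delta_r$. The last two extend plurisubharmonically across $\delta_r^{-1}(D)$ by~\eqref{E:curv}, (A2) and Lemma~\ref{L:mono}. Thus, uniformly on compact subsets of $\C^n$,
\begin{equation}\label{E:unif}
K_r\lesssim1,\qquad g_r\gtrsim|dz|^2,\qquad r^{-2}|\kappa|^2\circ\delta_r\to0 .
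\end{equation}
In particular $g_\infty$ satisfies (A2) and (A3) on $\C^n$. By the Chern--Levine--Nirenberg inequality it has locally finite volume.

\begin{prop}\label{P:split}
The coordinates $z=(u,v)\in\C^{n-k}\times\C^k$ can be chosen so that $\nu(u_i)=(\Delta_i,0)$, $\nu(v_j)=(d_j,d_j)$ and $g_\infty=g'(u)\oplus g''(v)$. Here $g'$ is a special K\"ahler cone with rational weights $\Delta_i\ge1$, and $g''$ is the flat metric on $\C^k/W$ for a Weyl group $W$ with basic invariants $v_j$.
\end{prop}

\begin{proof}
\emph{Splitting.} The Levi-Civita derivative $\Pi$ of $\xi''$ is the projection onto the second local factor. It is parallel, hence holomorphic on $\Om$. Replace the $j$th factor of $dz_1\wedge\dots\wedge dz_n$ by $dz_i\circ\Pi$. The resulting form $\Pi_{ij}\,dz_1\wedge\dots\wedge dz_n$ has locally bounded $g_\infty$-norm on $\C^n$ by (A2). Since the volume is locally finite, this form is locally square integrable. Hence $\Pi$ extends holomorphically to $\C^n$.

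The kernel and the image of $\Pi$ define complementary regular foliations. They are invariant under the compact torus generated by $I\xi'$ and $I\xi''$. Linearizing its action on the two local leaf spaces at the origin, we obtain homogeneous coordinates $(u,v)$ adapted to the foliations. They satisfy $\xi''u=0$ and $\xi'v=0$. As all $\lambda_i$ are positive, they are polynomials in $z$ and form a global coordinate system, which we use in place of $z$.

The slices of $\Om$ are connected, so the local product decompositions combine to $g_\infty=g'(u)\oplus g''(v)$, and likewise for the connection. Both factors satisfy (A2) and (A3). The function $|du_i|_{g'}$ is homogeneous of degree $\Delta_i-1$ and bounded near the origin, so $\Delta_i\ge1$.

\emph{Holonomy.} Take a connected open set $\Om_0\Subset\Om$ whose loops generate $\pi_1(\Om)$. For small $r$, parallel transport in $r$ identifies the local systems $\delta_r^*V$ on $\Om_0$ with one local system $V_2$. By~\eqref{E:conv}, a local section $X$ satisfies
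\[
|X|_g^2\asymp|\re da'(X)|^2+|\re db'(X)|^2+L\,|\re da''(X)|^2+L^{-1}|\re db''(X)|^2 .
\]
Therefore the sections whose norm tends to zero as $r\to0$, and those whose norm stays bounded, form local subsystems $V_0\subset V_1\subset V_2$. Locally these are the image and the kernel of $\mathbf N$, so they are rational with respect to the lattice.

By~\eqref{E:conv} again, $X\mapsto\lim r\,\delta_r^*X$ identifies $V_1/V_0$ with the parallel vector fields of the first factor. Thus $g'$ satisfies (A1) and is a special K\"ahler cone. Similarly, $X\mapsto\lim rL^{-1/2}\delta_r^*X$ identifies $V_2/V_1$ with the parallel real subbundle $\{\im d\hat a''=0\}$ of the second factor. Hence the holonomy group $W$ of $g''$ lies in $O(k)$ and preserves a lattice. In particular it is finite.

\emph{The flat factor.} The components $\hat a''$ of $\xi''$ in a parallel orthonormal frame form a multivalued local isometry to $\C^k$ with monodromy $W$. Invariant polynomials in $\hat a''$ are locally bounded and homogeneous in $v$, so they are polynomials in $v$. They define a homogeneous morphism $\Phi\colon\C^k_v\to\C^k/W$. Since $|\hat a''|^2$ is strictly plurisubharmonic on $\C^k_v$, we have $\Phi^{-1}(0)=\{0\}$. Hence $\Phi$ is finite.

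Let $\tilde C\to\C^k_v$ be the normal branched $W$-cover defined by the holonomy. Then $\Phi$ lifts to a finite equivariant map $\hat a''\colon\tilde C\to\C^k$. Along a prime divisor of $\tilde C$, let $e$ be the ramification index of $\hat a''$ and $e'$ that of $\tilde C\to\C^k_v$. The forms $dv_j$ are locally bounded in the flat metric, which forces $e\le e'$.

The inertia group of the divisor has order $e'$ and fixes a hypersurface of $\C^k$ pointwise. Since $W\subset O(k)$, this group is trivial or generated by one reflection. In the second case the equation of the mirror pulls back to an anti-invariant function vanishing to order $e$, so $e$ is odd. In both cases $e=1$.

By purity of the branch locus, $\hat a''\colon\tilde C\to\C^k$ is a connected unramified cover, hence an isomorphism. So $\Phi$ is an isomorphism and $\C^k/W$ is smooth. By the Shephard--Todd theorem $W$ is generated by reflections, and the $v_j$ are basic invariants.
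\end{proof}

Thus $K_\infty=K'(u)+K''(v)$. This function is continuous by Lemma~\ref{L:pot}. It is positive away from the origin, since it is homogeneous and strictly plurisubharmonic. Put
\[
M=K'-\tfrac12K''\log(K'+K'').
\]
Then $r^{-2}M\circ\delta_r\to K_\infty$ locally uniformly on $\C^n\setminus\{0\}$. Every point $z\ne0$ near the origin has the form $\delta_r(p)$ with $K_\infty(p)=1$, and $r\to0$ as $z\to0$. It remains to control $K$ when $p$ is close to the complement of $\Om$.

\begin{prop}\label{P:unif}
We have $K(z)/M(z)\to1$ as $z\to0$.
\end{prop}

\begin{proof}
By~\eqref{E:unif}, $K_r\to K_\infty$ in $L^1_{\rm loc}(\C^n)$. Hartogs' lemma gives $\limsup K/M\le1$. Put $\vartheta=\liminf K/M$. Lemma~\ref{L:vol} and the lower bound for $g_r$ in~\eqref{E:unif} show that $\sqrt K\ge\dist\gtrsim r$ on $\delta_r\{K_\infty=1\}\setminus D$. Hence $\vartheta>0$.

Up to a constant factor, the density of $(dd^cK_r)^n$ is $e^{-\Psi_r}$, where $\Psi_r=\log|dz_1\wedge\dots\wedge dz_n|^2_{g_r}$. These functions are plurisubharmonic and converge in $L^1_{\rm loc}$ to a function $\Psi_\infty$ with $e^{-\Psi_\infty}\in L^1_{\rm loc}$. On a given compact set, $e^{-\Psi_\infty}$ lies in $L^q$ for some $q>1$, by the openness theorem~\cite{Be}. By the semicontinuity theorem~\cite[Thm.~0.2]{DK}, the densities $e^{-\Psi_r}$ are then uniformly bounded in $L^q$, after decreasing $q>1$.

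Suppose that $\vartheta<1$. Choose $r\to0$ and $p_r\to p$ with $K_\infty(p_r)=1$ and $K_r(p_r)\to\vartheta$. On a small closed ball $B'$ of radius $s$ about $p$ we have $K_r\ge\vartheta K_\infty-o(1)$. For small $\e>0$ the function
\[
\varphi=\vartheta K_\infty+\e\bigl(s^2/2-|z-p|^2\bigr)
\]
is plurisubharmonic and less than $K_\infty$ on $B'$. For small $r$ the sets $G_r=\{K_r<\varphi\}\cap B'$ stay away from $\partial B'$, and their Lebesgue measure tends to zero.

Let $\psi_r$ be the plurisubharmonic solution of $(dd^c\psi_r)^n=1_{G_r}(dd^cK_r)^n$ on $B'$ with zero boundary values. Ko\l odziej's estimate~\cite{Ko} gives, for $1<q'<q$,
\[
\|\psi_r\|_{L^\infty}\lesssim\|1_{G_r}e^{-\Psi_r}\|_{L^{q'}}^{1/n}\to0 .
\]
The comparison principle on $G_r$ yields $K_r\ge\varphi+\psi_r$. This contradicts $\varphi(p_r)-K_r(p_r)\to\e s^2/2$.
\end{proof}

\begin{ex}\label{X:log}
Let $W\subset O(k)$ be an irreducible Weyl group and $A$ the orbit of a root, or let $k=1$, $W=\{1\}$ and $A=\{\pm1\}$. Choose $c_0>0$ with $c_0\sum_{\alpha\in A}\alpha\otimes\alpha=1_k$. The period matrix
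\[
\tau=-ic_0\sum_{\alpha\in A}\alpha\otimes\alpha\,\log\alpha(a),
\]
familiar from one-loop computations in gauge theory, is locally a Hessian. It defines a $W$-invariant special K\"ahler structure near the origin, away from the hyperplanes $\alpha(a)=0$, with the bounded potential
\[
K=c_0\sum_{\alpha\in A}|\alpha(a)|^2\bigl(1-\log|\alpha(a)|\bigr).
\]
The metric dominates the flat one. The monodromy and $W$ preserve the lattice on which all $\alpha(\re da)$ are integers and $\re db\in2\pi c_0\,\mathbb ZA$. So the structure descends to an admissible one near the origin of $\C^k/W$.

Under $a\mapsto ra/\sqrt L$ the metrics $r^{-2}g$ converge to the flat metric away from the hyperplanes, and $r^{-2}K\to|a|^2$ locally uniformly. Taking products gives such a structure for every Weyl group.
\end{ex}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Part (i) is Proposition~\ref{P:split}. By~\eqref{E:K}, \eqref{E:unif} and Proposition~\ref{P:unif},
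\[
|\operatorname{grad}\sqrt K|^2=1+\frac{|\kappa|^2}{4K}\to1\qquad\text{as } z\to0 .
\]
Hence $\dist\ge(1-o(1))\sqrt K$. Together with Lemma~\ref{L:vol} and Proposition~\ref{P:unif} this gives $\dist^2=(1+o(1))K=(1+o(1))M$, which is (ii).

For uniqueness, consider any coordinates satisfying (i) and (ii). Give $u_i$ the degree $(\Delta_i,0)$ and $v_j$ the degree $(d_j,d_j)$. If the Taylor series of $f\in\mathcal O$ has least degree $(\lambda,\mu)$, then (ii) implies
\[
\sup_{\dist\le r}|f|\asymp r^\lambda L^{-\mu/2}.
\]
So the filtration by degree depends on $g$ only. For two such coordinate systems, the maps $\tilde\delta_r^{-1}\circ\delta_r$ therefore converge to a polynomial automorphism of $\C^n$ which preserves degrees. It identifies the two limits together with their fields $\xi'$ and $\xi''$, and hence identifies their factors.

Finally, given $g'$ and $W$, take the product of $g'$ with the structure of Example~\ref{X:log}. It satisfies (i) by construction. It satisfies (ii) because its rescaled potentials converge locally uniformly to $K'+K''$, and $\dist^2=(1+o(1))K$ as shown above.
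\end{proof}

\section{Holomorphic Lagrangian fibrations}

Let $(X,\om_X)$ be a K\"ahler manifold of dimension $2n$ with a holomorphic symplectic form $\sigma$. By a Lagrangian fibration we mean a proper holomorphic map $f\colon X\to B$ onto a complex manifold whose fibres are connected, of pure dimension $n$, and Lagrangian.

The smooth fibres are tori $T_b^*B/\Lambda_b$. The special K\"ahler metric is dual to the flat metrics in the classes $[\om_X|_{f^{-1}(b)}]$, and the lattices $\Lambda_b$ are $\nabla$-parallel~\cite{Fr,Hi}. Equivalently, $\om$ is a constant multiple of the fibre integral $f_*(\sigma\wedge\bar\sigma\wedge\om_X^{n-1})$.

\begin{prop}\label{P:fib}
The special K\"ahler structure of a Lagrangian fibration is admissible.
\end{prop}

\begin{proof}
Condition (A1) holds because of the lattices $\Lambda_b$.

A local holomorphic $1$-form $\alpha$ on $B$ defines, by means of $\sigma$, a vertical holomorphic vector field on $X$. Its $\om_X$-length is bounded over compact subsets of the base. The flat metric of a smooth fibre is the average of $\om_X$ under translations, so $|\alpha|_g$ is locally bounded as well. This is (A2).

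By Varouchas~\cite{Va}, we have $\om_X^{n+1}=dd^c\chi$ near any fibre, for a smooth real $(n,n)$-form $\chi$. The smooth fibres have constant volume, so $f_*\chi$ is a locally bounded potential of $f_*\om_X^{n+1}$. For a large constant $C$, the current $Cf_*\om_X^{n+1}$ is locally the sum of $\om$ and another closed positive current. The potentials of both summands are bounded above and their sum is bounded. Hence each is bounded, which is (A3).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:main}]
The first claim follows from Proposition~\ref{P:fib}. By (ii) and the uniform $L^q$ bound for the volume densities,
\[
r^{-2n}\vol\{\dist\le r\}\to\vol_{g_\infty}\{K_\infty\le1\}.
\]
Divided by $\pi^n/n!$, the right hand side is the generalized Lelong number of $\C^n$ with respect to the plurisubharmonic weight $\frac12\log K_\infty$. By homogeneity this weight differs from $\log\max_i|z_i|^{1/\lambda_i}$ by a bounded function. The comparison theorem for Lelong numbers~\cite[III.7]{Dem} therefore gives the value $1/(\lambda_1\cdots\lambda_n)$. It remains to use $d_1\cdots d_k=|W|$.
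\end{proof}

\end{document}
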